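\documentclass[oneside,english,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{nota}{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[An $h$-principle for scalar-flat metrics]{An $h$-principle for scalar-flat metrics with constant boundary mean curvature in a fixed conformal class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe how far compactness can fail for the scalar-flat metrics with constant boundary mean curvature in one conformal class. In every sufficiently high dimension we construct a smooth uniformly convex Euclidean domain on which the metrics with mean curvature equal to a given constant approximate, outside a fixed boundary set of arbitrarily small measure, all the scalar-flat conformal metrics with mean curvature at least that constant. For $n\ge49$ we obtain the same result on manifolds with umbilic boundary. In particular the closure of the set of solutions is infinite dimensional, and a limit of solutions need not be a weak solution.
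\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\ge3$ with boundary. As a higher dimensional version of the Riemann mapping theorem, Escobar \cite{Es} asked for a scalar-flat conformal metric whose boundary has constant mean curvature. Set
\[
L_g=-\Delta_g+\frac{n-2}{4(n-1)}R_g,\qquad B_g=\frac{\partial}{\partial\nu}+\frac{n-2}{2}h_g,
\]
where $R_g$ is the scalar curvature, $h_g$ the mean curvature and $\nu$ the outer normal. We always assume that $g$ is of \emph{positive type}, that is, the quadratic form of $(L_g,B_g)$ is coercive on $H^1(M)$. The question is then to find a positive solution of
\begin{equation}\label{eq:P}
\begin{cases}
L_gu=0&\text{in }M,\\
B_gu=(n-2)u^{\frac n{n-2}}&\text{on }\partial M,
\end{cases}
\end{equation}
which means that $u^{4/(n-2)}g$ is scalar-flat with mean curvature $2$. Solutions exist by the work of Escobar, Marques \cite{M1}, Almaraz \cite{A3}, Chen \cite{Ch}, and Mayer and Ndiaye \cite{MN}.

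Compactness of the set of solutions, when $M$ is not conformal to the ball, was obtained under various hypotheses by Felli and Ould Ahmedou \cite{FA}, Almaraz \cite{Al}, and Kim, Musso and Wei \cite{KMW}. Ghimenti and Micheletti \cite{GM} proved it for umbilic boundaries in every dimension $n>8$, provided the Weyl tensor has no zero on $\partial M$. Almaraz \cite{A2} found counterexamples for $n\ge25$. Recently Gong, Kim, Musso and Wei \cite{GKMW1,GKMW2} determined the critical dimensions: compactness holds in general exactly for $n\le14$, and for umbilic boundaries exactly for $n\le21$. For closed manifolds the critical dimension is $24$ \cite{B,BM,KMS}, and above it Gong and Li \cite{GL} found solutions with unbounded volume.

These results leave open what remains of compactness in high dimension. In the counterexamples just quoted the solutions tend to zero away from one point, so they are compatible with compactness in a weak sense. Our aim is to determine what a limit of solutions can be.

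We identify a function on $\partial M$ with its $L_g$-harmonic extension, and we denote by $\cS(g)$ the set of positive solutions of \eqref{eq:P}. A \emph{supersolution} is a nonnegative $v\in L^{n/(n-2)}(\partial M)$ whose \emph{defect}
\[
B_gv-(n-2)v^{\frac n{n-2}}
\]
is a nonnegative measure. Smooth positive supersolutions correspond to the scalar-flat conformal metrics with mean curvature at least $2$. The set $\cS^+(g)$ of supersolutions is convex and compact in $L^1(\partial M)$ (Lemma \ref{lem:super}). Hence it contains the closure $\overline{\cS(g)}$ of $\cS(g)$ in $L^1(\partial M)$. We show that, on almost the whole boundary, this elementary constraint can be the only one.

\begin{defn}\label{def:flex}
The metric $g$ is \emph{flexible} on a compact set $K\subset\partial M$ if:
\begin{enumerate}
\item for every $v\in\cS^+(g)$ there is $u\in\overline{\cS(g)}$ with $u\le v$ on $\partial M$ and $u=v$ almost everywhere on $K$;
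\item every measure carried by $K$ which is the defect of a supersolution is the defect of an element of $\overline{\cS(g)}$.
\end{enumerate}
\end{defn}

By (1), a function on $K$ is an $L^1(K)$ limit of solutions if and only if it is the restriction of a supersolution. Our main results are the following.

\begin{thm}\label{thm:domain}
There is $n_0$ such that, for every $n\ge n_0$ and $\delta>0$, there exist a smooth uniformly convex domain $M\subset\R^n$, arbitrarily close to the unit ball in $C^\infty$, and a compact set $K\subset\partial M$ with $|\partial M\setminus K|<\delta$, such that the Euclidean metric of $M$ is flexible on $K$.
\end{thm}

\begin{thm}\label{thm:umb}
Let $n\ge49$. Let $(M,g_0)$ be of positive type with umbilic boundary, and locally conformally flat near an open set $\Omega\subset\partial M$. For every $\delta>0$ there exist a smooth metric $g$ with umbilic boundary, arbitrarily close to $g_0$ in $C^\infty$, and a compact set $K\subset\Omega$ with $|\Omega\setminus K|<\delta$, such that $g$ is flexible on $K$.
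\end{thm}

We stress that in both theorems a single metric works for all supersolutions. If the metric is allowed to vary, no exceptional set is needed.

\begin{thm}\label{thm:haus}
If $\Omega=\partial M$ in Theorem \ref{thm:umb}, there are metrics $g_j\to g_0$ in $C^\infty$, with umbilic boundary, such that $\cS(g_j)\to\cS^+(g_0)$ in the Hausdorff distance of $L^1(\partial M)$. For the unit ball and $n\ge n_0$ the $g_j$ can instead be taken isometric to convex Euclidean domains.
\end{thm}

Suppose that $g$ is flexible on a set $K$ of positive measure. Every scalar-flat conformal metric with positive mean curvature becomes a supersolution after a dilation. So the restriction of $\overline{\cS(g)}$ to $K$ is an infinite dimensional convex set. Moreover $\overline{\cS(g)}$ contains nonzero functions with arbitrarily small supremum, and these are not weak solutions. Thus $\cS(g)$ is bounded but not precompact in $L^{n/(n-2)}(\partial M)$. By \cite{GM}, no umbilic metric near $g_0$ behaves in this way if the Weyl tensor of $g_0$ has no zero on $\partial M$. We do not claim that the dimension $49$ is optimal, and we have not computed $n_0$.

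The theorems are related to the $C^0$ density of metrics of prescribed scalar curvature among metrics with a lower bound on it; see \cite{Gr,ART,Wan}. There the unknown is the whole metric and the problem is underdetermined. Here the equation is a determined elliptic one, with a fixed smooth background.

The proof replaces the defect by a cloud of bubbles, in the spirit of the homogenization of Cioranescu and Murat \cite{CM}. A bubble of size $\ep$ carries flux of order $\ep^{(n-2)/2}$, so about $\ep^{-(n-2)/2}$ bubbles are needed. A smooth metric cannot provide a separate perturbation for each of them. We therefore place them on $m$-dimensional spheres, with $m>(n-2)/2$, and we use one polynomial perturbation for each sphere. It fixes the sizes and the transversal positions of the bubbles, by the mechanism of \cite{AM,B,BM,A2}. The positions along the spheres are found by maximizing the energy and comparing with the configuration in which one bubble is removed. This idea comes from the work of Lin, Ni and Wei \cite{LNW} and Ao, Wei and Zeng \cite{AWZ} on spikes. Estimates uniform in the number of bubbles appear in \cite{LWX,GL}; ours take the form of a pointwise bound for the linearized Green operator (Lemma \ref{lem:linear}). Bubbles are inserted one at a time on a nonzero background in \cite{HJWXZ}.

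Section \ref{sec:prelim} fixes the notation, and Section \ref{sec:super} reduces the problem to nondegenerate smooth supersolutions. Section \ref{sec:one} describes the perturbations of the metric. Sections \ref{sec:many} and \ref{sec:energy} contain the construction with many bubbles, and Section \ref{sec:proof} the proofs of the theorems. The energy of one bubble is computed in the Appendix.

\section{Preliminaries and notations}\label{sec:prelim}

\begin{nota}
We set $X=\partial M$ and
\[
N=n-1,\quad a=\frac{n-2}2,\quad p=1+\frac1a,\quad c=n-2,\quad c_n=\frac{n-2}{4(n-1)}.
\]
Note that $N-2a=1$ and $a(p+1)=N$. The distance of $M$ is $d$. Unless otherwise stated, balls and integrals are taken in $X$ or in $\R^N=\partial\R^n_+$. We write $f_1\asymp f_2$ if $f_1/f_2$ is bounded above and below by positive constants.

The operator $A=A_g$ sends a function on $X$ to $B_g$ of its $L_g$-harmonic extension, so that \eqref{eq:P} reads $Au=cu^p$. We denote by $G=G_g$ its inverse and the kernel of the inverse. For the Euclidean half space we write $A_e$ and $G_e$; the latter is a multiple of $|x-y|^{-2a}$.
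\end{nota}

The equation and the notion of supersolution are conformally covariant. We use the following standard properties, which are uniform for $g$ in a small $C^\infty$ neighbourhood of a metric $g_0$ of positive type.
\begin{enumerate}
\item[(G1)] $G_g(x,y)\asymp d(x,y)^{-2a}$.
\item[(G2)] $G_g/G_{g_0}\to1$ uniformly as $g\to g_0$ in $C^\infty$.
\item[(G3)] If two such metrics agree on a half ball, the difference of their kernels is bounded on any smaller concentric ball.
\end{enumerate}

A \emph{potential} is a function $\omega=G\nu$ with $\nu\ge0$ bounded and nonzero. The Kato norm of a function $\mathcal V$ is
\[
[\mathcal V]=\sup_x\int d(x,y)^{-2a}|\mathcal V(y)|\,dy.
\]
By (G1) we have the $3G$ inequality $G(x,y)G(y,w)\le CG(x,w)(G(x,y)+G(y,w))$. Therefore every potential satisfies
\begin{equation}\label{eq:3G}
G(|\mathcal V|\omega)\le C[\mathcal V]\,\omega,\qquad \frac1{|B|}\int_B\omega\le C\inf_B\omega\quad\text{for every ball }B.
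\end{equation}
The second inequality is checked on the kernel, and it includes $B=X$. Since $G^{N+1}$ has a bounded kernel, iteration gives, for bounded $\phi$,
\begin{equation}\label{eq:iter}
|\phi|\le C(\omega+G|\phi|)\quad\Longrightarrow\quad|\phi|\le C'(\omega+\|\phi\|_{L^1}).
\end{equation}

For $P=(\xi,\mu)\in\R^N\times(0,\infty)$ the bubble
\[
U_P(x,t)=\Big(\frac{\mu}{(\mu+t)^2+|x-\xi|^2}\Big)^a
\]
is harmonic, and its trace solves $A_eU_P=cU_P^p$. Fix $x_0$ and $\ep$. Put $U=U_{(x_0,\ep)}$ and $Z_\alpha=\ep\,\partial_{P_\alpha}U_P|_{P=(x_0,\ep)}$ for $0\le\alpha\le N$. The $Z_\alpha$ span the kernel of $A_e-pcU^{p-1}$ in the energy space (see \cite{Al}). Fix a smooth function $0\le\chi_0\le1$ on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,1)$. Define $\ell\phi\in\mathbb C^{N+1}$ by
\[
(\ell\phi)_\alpha=\int\chi_0(|x-x_0|/\ep)\,U^{p-1}Z_\alpha\,\phi,
\]
and let $\ell^*$ be the transpose. The matrix $(\ell Z_\beta)_\alpha$ is positive definite and independent of $\ep$. We write $(\ell\phi)^2=\sum_\alpha(\ell\phi)_\alpha^2$. All pairings are bilinear, also for complex functions.

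\begin{lem}\label{lem:euc}
Let $\bar T=pcU^{p-1}-\ell^*\ell$. Then $A_e-\bar T$ is invertible on the energy space, and $I-G_e\bar T$ is invertible on $\{\phi:\phi/U\in L^\infty\}$. If $\phi$ belongs to this space and $|\phi-G_e\bar T\phi|\le\omega$ for a Euclidean potential $\omega$, then $|\phi|\le C(n)\omega$.
\end{lem}

\begin{proof}
Divide by $U$ and project stereographically. Then $G_e$ becomes the Green operator of a Euclidean ball, potentials become potentials, and $\bar T$ becomes a constant plus a finite rank operator with bounded kernel. If $A_e\phi=\bar T\phi$, pairing with the $Z_\alpha$ gives $\ell\phi=0$. So $\phi$ is a combination of the $Z_\alpha$, and hence $\phi=0$. The Fredholm alternative gives invertibility, also on $L^1$ of the sphere. There we obtain $\|\phi\|_{L^1}\le C\|\omega\|_{L^1}\le C\inf\omega$, and we conclude by \eqref{eq:iter}.
\end{proof}

\section{Supersolutions}\label{sec:super}

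\begin{lem}\label{lem:super}
The set $\cS^+(g)$ is convex, bounded in $L^p$ and compact in $L^1$. If $g_j\to g$ smoothly and $v_j\in\cS^+(g_j)$, a subsequence converges in $L^1$ to an element of $\cS^+(g)$. Smooth positive functions with strictly positive defect are dense in $\cS^+(g)$.
\end{lem}

\begin{proof}
Pairing with $G1>0$ gives $c\int v^pG1\le\int(Av)\,G1=\int v$. This bounds $\|v\|_{L^p}$ and the mass of $Av$, uniformly for nearby metrics. Since $G$ is compact from measures to $L^1$, the assertions on compactness follow from Fatou's lemma. Convexity is clear.

After the conformal change with factor $G1$ we have $A1>0$. The semigroup $e^{-tA}$ is smoothing, preserves positivity and satisfies $e^{-tA}1\le1$. If $v$ has defect $\mathfrak m$, Jensen's inequality gives
\begin{equation}\label{eq:semi}
Ae^{-tA}v\ge c(e^{-tA}v)^p+e^{-tA}\mathfrak m.
\end{equation}
For $v\ne0$ and $0<\theta<1$ the function $\theta e^{-tA}v$ is thus smooth and positive, with strictly positive defect. We let $t\to0$ and $\theta\to1$, or $\theta\to0$ to approximate $0$.
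\end{proof}

\begin{defn}
Let $\Omega\subset X$ be open. A smooth positive supersolution $v$ is \emph{$\Omega$-regular} if its defect has compact support in $\Omega$ and $A-pcv^{p-1}$ is invertible.
\end{defn}

\begin{lem}\label{lem:bal}
Let $\Omega\subset X$ be open and nonempty, $v\in\cS^+(g)$ and $\delta>0$. There is an $\Omega$-regular $w$ with $\|w-v\|_{L^1(\Omega)}+\|(w-v)_+\|_{L^1(X)}<\delta$.
\end{lem}

\begin{proof}
We may assume that $v$ is smooth with strictly positive defect. Take a nonzero $\zeta\in C_c^\infty(\Omega)$ with $\zeta\ge0$ and $\int_{\Omega\cap\{\zeta=0\}}v<\delta/2$. For $t>0$ consider
\[
(A+t\zeta)w=cw^p+t\zeta v.
\]
The inverse of $A+t\zeta$ has a positive kernel. Monotone iteration from $0$ gives a minimal solution $w_t$, which is smooth and satisfies $0<w_t<v$. Its defect is $t\zeta(v-w_t)\ge0$. Moreover
\[
t\int\zeta(v-w_t)\le\int Aw_t=\int w_t\,A1\le C,
\]
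so $w_t\to v$ in $L^1(\{\zeta>0\})$ as $t\to\infty$.

For $t'>t$ the function $w_{t'}$ is a supersolution of the problem for $t$, and not a solution. Hence $w_{t'}>w_t$. Each eigenvalue of $A-pcw_t^{p-1}$ is therefore strictly decreasing in $t$, and $w_t$ is $\Omega$-regular for all but countably many $t$.
\end{proof}

\section{The perturbation of the metric}\label{sec:one}

Let $m+q=N$ and write $x=(x',x'')\in\R^{m+1}\times\R^{q-1}$. For small $r$ consider the $m$-dimensional sphere $S=\{|x'|=r,\ x''=0\}$. Near $S$ we use the transversal coordinates $y=(|x'|-r,x'')\in\R^q$, whose differentials are orthonormal. Put $\chi=\chi_0(|y|/r^2)\chi_0(t/r^2)$. We consider two types of metrics $\bar g$ on $\R^n_+$.

\smallskip
\noindent\emph{Type I.} Here $n\ge49$, $q=12$, $d_0=8$, and
\[
\bar g=\exp(h),\qquad h=\ep^k\chi\sum_{i,j}H_{ij}(y/\ep)\,dy_i\,dy_j,
\]
where $H$ is a trace-free symmetric matrix of polynomials of degree at most $8$. The boundary is totally geodesic.

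\smallskip
\noindent\emph{Type II.} Here $n$ is large, $q=22$, $d_0=3$, and
\[
\bar g=(1+|\nabla_x\psi|^2)^{-1/N}\Psi^*g_{\rm euc},\qquad\Psi(x,t)=(x,t+\psi),\qquad\psi=\ep^{k+1}\chi\,\Phi(y/\ep),
\]
where $\Phi$ is a polynomial of degree $4$. Thus $\bar g$ is conformal to a Euclidean domain.

\smallskip
In both cases $a<m<2a$, and we can fix a real number $k$ with
\begin{equation}\label{eq:k}
d_0<k<a\Big(1-\frac am\Big).
\end{equation}
For type II this is clear for large $n$. For type I we have $m=2a-11$, and the condition is $a^2-27a+88>0$, which holds for $a\ge47/2$.

The metric $\bar g$ is invariant under $O(m+1)$ and induces the Lebesgue measure on $\R^N$. Since $k>d_0$, it tends smoothly to the Euclidean metric as $\ep\to0$ with $r$ fixed. We denote its operators by $\bar A$ and $\bar G$. For $x_0\in S$ and small $z=(\eta,\vartheta)\in\mathbb C^q\times\mathbb C$ we put
\[
P(x_0,z)=\Big(x_0+\ep\sum_j\eta_j\nabla y_j(x_0),\ \ep(1+\vartheta)\Big).
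\]
The function $U_P$ is holomorphic in $z$, and $U_P=(1+O(|z|))U$ uniformly. We use complex parameters in order to deduce estimates on derivatives from Cauchy's inequalities.

\begin{prop}\label{prop:one}
For $n\ge49$ in type I, and for $n\ge n_0$ in type II, the polynomials $H$ and $\Phi$ and a number $r_0>0$ can be chosen with the following property. For fixed $r$, small $\ep$ and $|z|\le r_0$, the equation
\begin{equation}\label{eq:V}
\bar AV=cV^p-\ell^*\ell(V-U_P),\qquad P=P(x_0,z),
\end{equation}
has a solution which is holomorphic in $z$ and satisfies $V/U_P\to1$ uniformly as $\ep\to0$. Its energy
\[
e(z)=\frac12\int V\bar AV-\frac c{p+1}\int V^{p+1}+\frac12\big(\ell(V-U_P)\big)^2
\]
does not depend on $x_0$, and for a constant $e_0$
\begin{equation}\label{eq:F}
\ep^{-2k}(e(z)-e_0)\to F(z)\quad\text{uniformly as }\ep\to0.
\end{equation}
The function $F$ does not depend on $r$, is real for real $z$, and has a nondegenerate critical point at $z=0$.
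\end{prop}

\begin{proof}
We translate $x_0$ to the origin and dilate by $1/\ep$. By conformal compactification and (G2), $\bar G/G_e\to1$ uniformly. For the Euclidean metric $U_P$ solves \eqref{eq:V}. So Lemma \ref{lem:euc} and the implicit function theorem give $V$, if $r_0$ is small. Local uniqueness and invariance under $O(m+1)$ show that $e$ is independent of $x_0$.

Put $\tau=\ep^k$. In the dilated coordinates $h$ and $\psi$ become $\tau h_\ep$ and $\tau\psi_\ep$. Here $h_\ep\to H(y)$ and $\psi_\ep\to\Phi(y)$ locally smoothly, and $y$ now denotes $q$ linear coordinates. They are supported in $|x|+t\le C/\ep$, and
\[
|\partial^jh_\ep|+|\partial^{j+1}\psi_\ep|\le C_r(1+|x|+t)^{d_0-j}.
\]
In particular $\tau(1+|x|+t)^{d_0}\to0$ uniformly on the support. Consider
\[
I_\tau(u)=\frac12\int_{\R^n_+}(|\nabla u|_{\bar g}^2+c_nR_{\bar g}u^2)\,dv_{\bar g}+\frac a2\int h_{\bar g}u^2-\frac c{p+1}\int u^{p+1},
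\]
and let $I_0+\tau I_1+\tau^2I_2+\dots$ be its expansion for fixed $h_\ep$ or $\psi_\ep$. We verify in the Appendix that $I_1(U_P)=0$ for every $P$. Since $2d_0<n-2$, the Hardy and trace inequalities give
\[
I_\tau(U_P)=e_0+\tau^2I_2(U_P)+o(\tau^2),\qquad I_\tau'(U_P)=\tau I_1'(U_P)+o(\tau).
\]
The second relation holds in the dual of $\dot H^1(\R^n_+)$. By dominated convergence $I_2(U_P)$ and $I_1'(U_P)$ have limits as $\ep\to0$, which are determined by $H$ or $\Phi$.

Let $\mathcal L=I_0''(U_P)+\ell^*\ell$, which is invertible by Lemma \ref{lem:euc}. Extend $V$ to an $L_{\bar g}$-harmonic function. Since $V/U_P\to1$ on $\R^N$, equation \eqref{eq:V} gives $(\mathcal L+o(1))(V-U_P)=-\tau I_1'(U_P)+o(\tau)$. Hence
\begin{equation}\label{eq:second}
\tau^{-2}(e(z)-e_0)=I_2(U_P)-\tfrac12\langle I_1'(U_P),\mathcal L^{-1}I_1'(U_P)\rangle+o(1),
\end{equation}
which proves \eqref{eq:F}.

Differentiating $I_1(U_P)=0$ in $P$, we see that $I_1'(U_P)$ annihilates the kernel of $I_0''(U_P)$. It follows that $\ell\mathcal L^{-1}I_1'(U_P)=0$. So the main term of \eqref{eq:second} is the critical value of
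\begin{equation}\label{eq:crit}
w\mapsto I_2(U_P)+I_1'(U_P)w+\tfrac12I_0''(U_P)(w,w).
\end{equation}
Equivalently, it is the coefficient of $\tau^2$ in $I_\tau(u_\tau)$ along any path with $u_0=U_P$ and $I'_\tau(u_\tau)=O(\tau^2)$. In particular it is unchanged by $\tau$-dependent changes of coordinates and of conformal factor. The choice of $H$ and $\Phi$ is made in Lemmas \ref{lem:I} and \ref{lem:II}.
\end{proof}

\section{Estimates for many bubbles}\label{sec:many}

In this section and the next, $g_0$ is Euclidean on finitely many disjoint half balls, and $\Omega$ is the union of their open flat faces. We fix an $\Omega$-regular function $v$ for $g_0$, with defect $f$.

Cover the support of $f$ by closed cubes $Q_l\subset\Omega$ of side $8r$ with disjoint interiors. Let $S_l$ be a copy of the sphere of Section \ref{sec:one} concentric with $Q_l$, and let $D_l$ be the concentric ball of radius $2r$. From now on $S=\bigcup_lS_l$. The metric $g$ is obtained from $g_0$ by inserting a copy of $\bar g$ near each $S_l$, and $A,G$ refer to $g$. For fixed $r$ we have $g\to g_0$ as $\ep\to0$.

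Define $s$ and $\lambda$ by $(r/s)^m=r^N\ep^{-a}$ and $\lambda=\ep/s$. For fixed $r$, \eqref{eq:k} and $m<2a$ give
\begin{equation}\label{eq:scales}
\ep^a\ll\lambda^{2a}\ll\ep^{2k}\qquad\text{as }\ep\to0.
\end{equation}
Let $\beta_0=c\int U_{(0,1)}^p$, and let $\nu_l$ be the integer part of $(\beta_0\ep^a)^{-1}\int_{Q_l}f$.

Fix a small $\kappa>0$, to be chosen in Proposition \ref{prop:max}. A \emph{configuration} $\bx=(x_i)$ consists of $\nu_l$ points on each $S_l$, with mutual distances at least $\kappa s$. The results of this section also hold when one point is deleted.

Constants $C$ may depend on $g_0$, $v$ and $\kappa$, while constants $C_*$ do not depend on $\kappa$. Neither depends on $r$, $\ep$ or $\bx$. Dependence on $r$ is shown by a subscript. The symbol $o(1)$ denotes a quantity which tends uniformly to zero when first $\ep\to0$ and then $r\to0$. All statements are meant for small $r$, and for $\ep$ small depending on $r$. Note that $\nu_l\le C_*(r/s)^m$.

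We write $D_i$ for the ball $D_l$ containing $x_i$, and $\ell_i$ for the functional $\ell$ centered at $x_i$. We set
\begin{gather*}
B_i=B(x_i,\kappa s/4),\qquad U_i=\ep^a(\ep^2+d(\cdot,x_i)^2)^{-a},\qquad b_i=\one_{B_i}U_i^{p-1},\\
\Theta=r^q(s+d(\cdot,S))^{1-q},\qquad\Theta_0=\max\Theta=\ep^as^{-2a}.
\end{gather*}
Here we used $2a-m=q-1$. We have $\Theta\asymp\Theta_0$ on $B_i$, and $\Theta_0\to\infty$. The approximate solution is the potential
\[
W=G\Big(cv^p+c\sum_i\one_{D_i}U_i^p\Big).
\]
Let $W_0$ be equal to $U_i$ on $B_i$ and to $v$ outside $\bigcup_iB_i$.

\begin{lem}\label{lem:cloud}
We have $U_i\le C\Theta$ outside $B_i$, and
\begin{gather}
\sum_i\one_{X\setminus B_i}U_i\le C(1+\Theta),\qquad\sum_i\Big(\frac s{s+d(\cdot,x_i)}\Big)^{2a}\le C,\label{eq:sum}\\
[\Theta^{p-1}]+\|\Theta\|_{L^1}=o(1),\label{eq:theta}\\
\int b_i\le C\lambda s^{2a},\qquad\Big[\sum_ib_i\Big]+\big[s^{-1}\one_{\bigcup B_i}\big]\le C,\label{eq:b}\\
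C_*^{-1}\le\frac W{1+\sum_iU_i}\le C_*,\qquad|W-W_0|\le o(1)W_0+C\Theta.\label{eq:W}
\end{gather}
\end{lem}

\begin{proof}
A ball of radius $\rho\ge\kappa s/4$ contains at most $C(\rho/s)^m$ points of a given $S_l$. Summing dyadically from $\rho\asymp s+d(x,S)$, and using $m<2a$, we find that the points of $S_l$ with $x\notin B_i$ contribute at most $C\Theta(x)$ to $\sum U_i(x)$. The cubes at distance more than $r$ from $x$ contribute at most $C_*\sum_lr^Nd(x,Q_l)^{-2a}\le C_*$. This proves the first assertion and the first part of \eqref{eq:sum}. The second part follows on dividing by $\Theta_0$.

Put $\alpha=(q-1)/a$. Since $m>a$, we have $\alpha<1$. Now $\Theta^{p-1}\le r^{1/a}(r/d(\cdot,S))^\alpha$, and
\[
\int_{B(x,\rho)}\big(r/d(\cdot,S)\big)^\alpha\le C\rho^N\big(1+(r/\rho)^\alpha\big).
\]
Dyadic summation gives $[\Theta^{p-1}]\le Cr^{1/a}$. Also $\|\Theta\|_{L^1}\le Cr$, because $S$ has codimension $q$.

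The bounds $\int b_i\le C\lambda s^{2a}$ and $[b_i]+[s^{-1}\one_{B_i}]\le C$ are elementary. We use the second for the ball nearest to $x$. For the other balls we use the first, or their volume, together with \eqref{eq:sum}. This gives \eqref{eq:b}.

By (G1)--(G3), $G(c\one_{D_i}U_i^p)$ is comparable to $U_i$ on $X$ and equals $(1+o(1))U_i$ on $B_i$. This proves the first part of \eqref{eq:W}, and the second part on $B_i$.

Let $x\notin\bigcup B_i$. The cubes within distance $r$ of $x$ contribute at most $C\Theta(x)$ to $W(x)$. The measure $c\sum\one_{D_i}U_i^p$ gives to $Q_l$ the mass $(1+o(1))\int_{Q_l}f+O(\ep^a)$. Hence the cubes at distance between $r$ and a fixed $\rho$ contribute $O(\rho)$. The remaining ones give a Riemann sum for $G_{g_0}f(x)$, up to $O(\rho)$. Since $\rho$ is arbitrary and $v=G_{g_0}(cv^p+f)$, the proof is complete.
\end{proof}

The next lemma is the main estimate. It holds for every potential, with a constant independent of the number of bubbles.

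\begin{lem}\label{lem:linear}
There is $\rho_0>0$ with the following property. Let $\mathcal V$ be a bounded complex function with $[\mathcal V-pc(v^{p-1}+\sum b_i)]\le\rho_0$, and put $T=\mathcal V-\sum\ell_i^*\ell_i$. Then $I-GT$ is invertible on $C(X)$, and for every potential $\omega$
\[
|\phi-GT\phi|\le\omega\quad\Longrightarrow\quad|\phi|\le C\omega.
\]
\end{lem}

\begin{proof}
Since $GT$ is compact, it suffices to prove the estimate. By \eqref{eq:3G} a term with small Kato norm can be absorbed. So we may assume
\[
T=pcv^{p-1}+\sum_iT_i,\qquad T_i=pcb_i-\ell_i^*\ell_i.
\]
The second inequality of \eqref{eq:3G}, on $B(x_i,\ep)$, shows that
\begin{equation}\label{eq:Ti}
|\phi|\le\omega\text{ on }B_i\quad\Longrightarrow\quad|T_i\phi|\le Cb_i\omega.
\end{equation}

\emph{Step 1. If $|\phi-GT_i\phi|\le\omega$ on $B_i$, then $|\phi|\le C\omega$ on $B_i$.}

The part of $\omega$ generated outside $2B_i$ is comparable to a constant on $B_i$. So there is a Euclidean potential $\bar\omega$, with compactly supported source, such that $\bar\omega\asymp\omega$ on $B_i$. Let $\bar\phi=\phi$ on $B_i$ and $\bar\phi=G_eT_i\phi$ on $\R^N\setminus B_i$, and put $\sigma=\sup|\bar\phi|/\bar\omega<\infty$. With $\bar T$ as in Lemma \ref{lem:euc},
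\[
\bar\phi-G_e\bar T\bar\phi=\one_{B_i}(\phi-G_eT_i\phi)-G_e\big(pcU^{p-1}\one_{\R^N\setminus B_i}\bar\phi\big).
\]
We have $|G-G_e|\le o(1)G_e$ on $B_i\times B_i$ and $[U^{p-1}\one_{\R^N\setminus B_i}]\le C\lambda$. By \eqref{eq:3G} and \eqref{eq:Ti} the right hand side is at most $(C+o(1)\sigma)\bar\omega$ in modulus. Lemma \ref{lem:euc} gives $\sigma\le C$.

\emph{Step 2. If $|\phi-\sum GT_i\phi|\le\omega$ on $X$, then $|\phi|\le C\omega$.}

Put $m_i=\int|T_i\phi|$ and $\Xi=G(\sum m_i|B_i|^{-1}\one_{B_i})$. Then $\Xi\asymp\sum m_i(s+d(\cdot,x_i))^{-2a}$. So $\Xi$ is comparable to a constant on each $B_i$, and there $\sum_{j\ne i}G|T_j\phi|\le C\Xi$. By Step 1 and \eqref{eq:Ti}, $|T_i\phi|\le Cb_i(\omega+\Xi)$. Hence
\[
m_i\le C\int b_i\omega+C\lambda s^{2a}\inf_{B_i}\Xi.
\]
We insert this in the definition of $\Xi$ and use \eqref{eq:3G} and \eqref{eq:b}:
\[
\Xi\le CG\Big(\sum_ib_i\omega\Big)+C\lambda\,G\big(s^{-1}\one_{\bigcup B_i}\Xi\big)\le C\omega+C\lambda\Xi.
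\]
Thus $\Xi\le C\omega$ and $|T_i\phi|\le Cb_i\omega$. The claim follows from \eqref{eq:3G}.

\emph{Step 3. Conclusion.}

Let $|\phi-GT\phi|\le\omega$. Step 2, with the potential $\omega+CG|\phi|$, and \eqref{eq:iter} give $|\phi|\le C(\omega+\|\phi\|_{L^1})$. We have $\int\sum b_i\omega\le C\|G(\sum b_i\omega)\|_{L^1}\le C\|\omega\|_{L^1}$, and $\int\sum b_i\le C\lambda/\Theta_0=o(1)$. Therefore
\[
\Big\|\sum_iGT_i\phi\Big\|_{L^1}\le C\|\omega\|_{L^1}+o(1)\|\phi\|_{L^1}.
\]
Since $v$ is regular, $I-G\,pcv^{p-1}$ has a uniformly bounded inverse on $L^1$. So $\|\phi\|_{L^1}\le C\|\omega\|_{L^1}\le C\inf\omega$.
\end{proof}

Let $\bz=(z_i)$ be complex, with $\max_i|z_i|\le r$, and put $P_i=P(x_i,z_i)$. We introduce the penalized functional
\[
J(u)=\frac12\int uAu-\frac c{p+1}\int u^{p+1}+\frac12\sum_i\big(\ell_i(u-U_{P_i})\big)^2,
\]
whose critical points satisfy
\begin{equation}\label{eq:pen}
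u=G\Big(cu^p-\sum_i\ell_i^*\ell_i(u-U_{P_i})\Big).
\end{equation}

\begin{lem}\label{lem:sol}
Equation \eqref{eq:pen} has a solution $u=(1+o(1))W$, which is locally unique and nondegenerate. It is smooth in $\bx$, holomorphic in $\bz$, and real for real $\bz$. Moreover $\|u-v\|_{L^1}=o(1)$.
\end{lem}

\begin{proof}
We use the norm $\sup|\phi|/W$. By Lemma \ref{lem:cloud} we have $W_0\le CW$, $[W^{p-1}]\le C$ and $[|W-W_0|^{p-1}]=o(1)$. Since $1<p<2$,
\[
|W^p-W_0^p|\le CW|W-W_0|^{p-1},\qquad\Big|v^p+\sum_i\one_{D_i}U_i^p-W_0^p\Big|\le CW\Theta^{p-1}.
\]
Furthermore $|\ell_i(W-U_{P_i})|\le o(1)+C\ep^a\Theta_0=o(1)$, so $|\ell_i^*\ell_i(W-U_{P_i})|\le o(1)b_iW$. By \eqref{eq:3G}, $W$ satisfies \eqref{eq:pen} up to an error $o(1)W$.

If $|u-W|\le\rho W$ with $\rho$ small, then
\[
\Big[u^{p-1}-v^{p-1}-\sum_ib_i\Big]\le C\rho+o(1).
\]
So Lemma \ref{lem:linear}, with $\omega=W$, inverts the derivative of \eqref{eq:pen} at $W$, and the derivative varies by at most $C\rho$ on this ball. The contraction principle and the implicit function theorem give $u$ and its dependence on the parameters. The last assertion follows from \eqref{eq:theta}, \eqref{eq:W} and $\sum_i\int_{B_i}(U_i+v)\le Cs$.
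\end{proof}

\section{The reduced energy}\label{sec:energy}

Let $\mathcal J(\bx,\bz)=J(u)$, with $u$ given by Lemma \ref{lem:sol}. An estimate of $\mathcal J$ with an error proportional to the number of bubbles would be of no use. We estimate instead the effect of a single bubble, which we label $1$. A prime denotes the objects obtained by deleting it.

\begin{lem}\label{lem:diff}
Put $\mathcal I(\bx)=c\int_{B_1}U_1^pW'$. Then
\[
\mathcal J(\bx,\bz)=\mathcal J(\bx',\bz')+e(z_1)-\mathcal I(\bx)+o(1)\lambda^{2a},
\]
and
\begin{equation}\label{eq:I}
C_*^{-1}\le\frac{\mathcal I(\bx)}{\ep^a+\sum_{j\ne1}(\ep/d(x_1,x_j))^{2a}}\le C_*.
\end{equation}
In particular $\mathcal I(\bx)\le C\lambda^{2a}$.
\end{lem}

\begin{proof}
Estimate \eqref{eq:I} follows from \eqref{eq:W}, because the radius of $B_1$ is at most a quarter of each distance $d(x_1,x_j)$. The last assertion then follows from \eqref{eq:sum} and \eqref{eq:scales}.

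Let $V$ be the solution of \eqref{eq:V} for $(x_1,z_1)$, and put
\[
\hat V=G(\one_{D_1}\bar AV),\qquad w=u'+\hat V.
\]
On $D_1$ we have $\bar AV=(1+o(1))cU_1^p$. Hence $w=(1+o(1))W$. By (G3), $\hat V=V+O_r(\ep^a)$ on $D_1$, while $\hat V=O_r(\ep^a)$ elsewhere. Consequently
\begin{equation}\label{eq:ehat}
\frac12\int\hat VA\hat V-\frac c{p+1}\int\hat V^{p+1}+\frac12\big(\ell_1(\hat V-U_{P_1})\big)^2=e(z_1)+O_r(\ep^{2a}).
\end{equation}

Let $Y=\Theta_0$ on $B_1$ and $Y=U_1$ elsewhere. On $B_1$ we have $|u'|\le C\Theta_0\le CU_1$. Everywhere $W^{p-1}\le C(\lambda/s+\sum b_j)$, because $\Theta_0^{p-1}=\lambda/s$. Using \eqref{eq:sum} and \eqref{eq:b} we obtain
\begin{equation}\label{eq:Y}
\int W^{p-1}Y^2\le C\frac\lambda s\,\ep^{2a}s^{N-4a}+C\sum_j\frac{\ep^{2a}\lambda s^{2a}}{(s+d(x_1,x_j))^{4a}}\le C\lambda^{2a+1}.
\end{equation}

\emph{Step 1. $J(u)=J(w)+O(\lambda^{2a+1})$.}

By the equations for $u'$ and $V$, the derivative of $J$ at $w$ is
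\[
\mathcal R=c\big(u'^p+\one_{D_1}V^p-w^p\big)+\sum_{j\ne1}\ell_j^*\ell_j\hat V+\ell_1^*\ell_1(w-V).
\]
Comparing $w$ with $V$ on $B_1$, and with $u'$ elsewhere, we find $|\mathcal R|\le CW^{p-1}Y$. The inequality $2Y(x)Y(y)\le Y(x)^2+Y(y)^2$ and \eqref{eq:Y} then give
\[
\int|\mathcal R|\,G|\mathcal R|\le C[W^{p-1}]\int W^{p-1}Y^2\le C\lambda^{2a+1}.
\]
The difference $\phi=u-w$ satisfies
\[
A\phi-\mathcal V\phi+\sum_j\ell_j^*\ell_j\phi=-\mathcal R,\qquad\mathcal V=pc\int_0^1(w+t\phi)^{p-1}dt.
\]
So $|\phi|\le CG|\mathcal R|$ by Lemma \ref{lem:linear}. Taylor's formula, this equation and \eqref{eq:3G} yield
\[
|J(u)-J(w)|\le C\int|\mathcal R||\phi|+C\int W^{p-1}|\phi|^2\le C\int|\mathcal R|\,G|\mathcal R|.
\]

\emph{Step 2. Expansion of $J(w)$.}

We pair the equation for $u'$ with $\hat V$ and use \eqref{eq:ehat}:
\begin{multline*}
J(w)-\mathcal J(\bx',\bz')-e(z_1)=-c\int\Big(\frac{w^{p+1}-u'^{p+1}-\hat V^{p+1}}{p+1}-u'^p\hat V\Big)\\
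+\frac12\sum_{j\ne1}(\ell_j\hat V)^2+\ell_1(\hat V-U_{P_1})\cdot\ell_1u'+\frac12(\ell_1u')^2+O_r(\ep^{2a}).
\end{multline*}
We have $|\ell_j\hat V|\le C(\ep/d(x_1,x_j))^{2a}$, $|\ell_1u'|\le C\lambda^{2a}$ and $\ell_1(\hat V-U_{P_1})=o(1)$. So the second line is $o(1)\lambda^{2a}$.

Outside $B_1$ the integrand is $O(W^{p-1}U_1^2)$, and \eqref{eq:Y} applies. On $B_1$ it equals $\hat V^pu'+O(U_1\Theta_0^p)$, and $\int_{B_1}U_1\Theta_0^p\le C\lambda^{2a+1}$. Finally $c\int_{B_1}\hat V^pu'=(1+o(1))\mathcal I(\bx)$.
\end{proof}

\begin{lem}\label{lem:z}
The function $\mathcal J(\bx,\cdot)$ has a unique critical point $\bz(\bx)$ with $\max|z_i|\le r/4$. It is real and nondegenerate. The critical value $\mathcal E(\bx)$ satisfies
\begin{equation}\label{eq:E}
\mathcal E(\bx)=\mathcal E'(\bx')-\mathcal I(\bx)+o(1)\lambda^{2a},
\end{equation}
where $\mathcal E'(\bx')$ does not depend on $x_1$.
\end{lem}

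\begin{proof}
Put $\mathcal D=\mathcal J(\bx,\bz)-\mathcal J(\bx',\bz')-e(z_1)$, and $\mathcal J_t=\mathcal J-(1-t)\mathcal D$ for $t\in[0,1]$. We apply Lemma \ref{lem:diff} to the $i$-th bubble. It shows that $\mathcal J_t-e(z_i)$ differs by $O(\lambda^{2a})$ from a function independent of $z_i$. By Cauchy's inequality, \eqref{eq:F} and \eqref{eq:scales},
\[
\ep^{-2k}\partial_{z_i}\mathcal J_t=\nabla F(z_i)+E_i(\bz)\qquad\text{for }\max_j|z_j|\le r/2,
\]
where $\sup_i\sup|E_i|\to0$ as $\ep\to0$. The $E_i$ are holomorphic. Cauchy's inequality along complex lines shows that their Lipschitz constants on $\max|z_j|\le r/4$, for the maximum norm, also tend uniformly to zero. Since $r$ is small, the map
\[
(z_i)\mapsto\big(z_i-F''(0)^{-1}\ep^{-2k}\partial_{z_i}\mathcal J_t\big)
\]
is a contraction of this set, and it preserves real points.

We obtain a unique critical point $\bz_t$, which is real and nondegenerate. The derivative in $t$ of the critical value is $\mathcal D(\bz_t)=-\mathcal I(\bx)+o(1)\lambda^{2a}$. For $t=0$ the variables separate, and the critical value is the sum of those of $\mathcal J(\bx',\cdot)$ and of $e$.
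\end{proof}

\begin{prop}\label{prop:max}
Given $\delta>0$, for small $r$ and then small $\ep$ the metric $g$ has a $C^\infty$ neighbourhood in which every metric $g'$ admits a solution $u\in\cS(g')$ with $\|u-v\|_{L^1}<\delta$.
\end{prop}

\begin{proof}
Consider at most $\nu_l$ points of $S_l$. For a small $c_*>0$, independent of $\kappa$, the balls of radius $c_*s$ around them cover at most half of $S_l$. The average of $\sum_j(\ep/|x-x_j|)^{2a}$ over the rest of $S_l$ is at most
\[
C_*\nu_lr^{-m}\ep^{2a}s^{m-2a}\le C_*\lambda^{2a}.
\]
The points on the other spheres add at most $C_*\ep^a$. We take $\kappa<c_*$. Then configurations exist, and they form a compact set. Moreover, in any configuration we can move $x_1$ to a point of the same sphere so that the new configuration $\tilde\bx$ has $\mathcal I(\tilde\bx)\le C_*\lambda^{2a}$.

Suppose that two points of $\bx$, one of which we call $x_1$, are at distance exactly $\kappa s$. By \eqref{eq:I} and \eqref{eq:E},
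\[
\mathcal E(\tilde\bx)-\mathcal E(\bx)\ge\big(C_*^{-1}\kappa^{-2a}-C_*-o(1)\big)\lambda^{2a}.
\]
We now fix $\kappa$ so small that this is positive. Then $\mathcal E$ attains its maximum only at configurations where no constraint is active. At such a point $(\bx,\bz(\bx))$ is critical for $\mathcal J$.

Put $t_i=\ell_i(u-U_{P_i})$. Let $\partial$ be one of the $q+1$ derivatives in $z_i$, or $\ep$ times one of the $m$ unit tangential derivatives in $x_i$. Since $u$ is critical for $J$,
\[
0=\partial\mathcal J=t_i\cdot\big((\partial\ell_i)(u-U_{P_i})-\ell_i\partial U_{P_i}\big).
\]
On $B(x_i,\ep)$ we have $u-U_{P_i}=o(1)U_i$. The functions $\partial U_{P_i}$ are the $Z_\alpha$, up to a rotation and an error $o(1)U_i$. So the matrix of this linear system is invertible, and $t_i=0$ for every $i$. Thus $u$ is a continuous positive solution of $Au=cu^p$, and it is smooth by elliptic regularity. By Lemma \ref{lem:sol}, $\|u-v\|_{L^1}=o(1)$.

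Finally, fix $r$ and $\ep$, and replace $g$ by a nearby metric $g'$ in the functional $J$. The solution of \eqref{eq:pen} and the critical point $\bz(\bx)$ are nondegenerate, and the set of configurations is compact. So they persist and depend continuously on $g'$. The maximum of $\mathcal E$ is still attained away from the constraints, and the matrices above remain invertible.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We call $(g_0,\Omega)$ \emph{admissible} in either of two situations. In type I it satisfies the hypotheses of Theorem \ref{thm:umb}. In type II we have $n\ge n_0$, $M$ is the closed unit ball, and $g_0=\iota^*g_{\rm euc}$ for an embedding $\iota$ which is close to the identity and equal to it near $\Omega$. In type II, closeness of admissible metrics means closeness of the embeddings. Norms and measures on $X$ refer to a fixed metric.

\begin{prop}\label{prop:step}
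Let $(g_0,\Omega)$ be admissible and $\delta>0$. There is an admissible pair $(g,\Omega')$ of the same type, with $g$ arbitrarily close to $g_0$, $\Omega'\subset\Omega$ and $|\Omega\setminus\Omega'|<\delta$, which has the following property. For all $g'$ in a neighbourhood of $g$, every $\Omega'$-regular function for $g_0$ is within $L^1$ distance $\delta$ of $\cS(g')$.
\end{prop}

\begin{proof}
Every point of $\Omega$ has a neighbourhood which is conformal to a Euclidean half ball. By Vitali's theorem we find finitely many disjoint closed half balls of this kind, whose open faces form a set $\Omega^0\subset\Omega$ with $|\Omega\setminus\Omega^0|<\delta/2$. After a fixed conformal change $g_0$ is Euclidean on them.

The $\Omega^0$-regular functions form a precompact set in $L^1$. We choose a finite $\delta/2$-net among them, and cubes $Q_l$ covering the supports of all their defects. The metric $g$ of Section \ref{sec:many} is then the same for all elements of the net; only the numbers $\nu_l$ change. We apply Proposition \ref{prop:max} to each element, and undo the conformal change.

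The metric is modified only within distance $Cr^2$ of $S$. This region meets $X$ in a set of measure $O(r^q)$, and we remove its closure from $\Omega^0$ to obtain $\Omega'$. In type I the boundary remains umbilic. In type II the charts are M\"obius maps, and $g$ is conformal to the metric induced by the embedding which is given in these charts by $\Psi$. We replace $g$ by that metric; the conformal factor tends smoothly to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:haus}]
Apply Proposition \ref{prop:step} with $\Omega=X$ and $\delta=1/j$, obtaining $g_j\to g_0$ and sets $\Omega'_j$. Since $\cS^+(g_0)$ is bounded in $L^p$, the integrals of its elements over $X\setminus\Omega_j'$ tend uniformly to zero. So by Lemma \ref{lem:bal} every element of $\cS^+(g_0)$ is within $o(1)$ of $\cS(g_j)$. The opposite inclusion is Lemma \ref{lem:super}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:domain} and \ref{thm:umb}]
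We start from $(g_0,\Omega)$, or from the unit ball with $\Omega=X$, and we iterate Proposition \ref{prop:step}. We obtain admissible pairs $(g_j,\Omega_j)$ with $\Omega_{j+1}\subset\Omega_j$ and $|\Omega_j\setminus\Omega_{j+1}|<2^{-j-2}\delta$. We take the successive perturbations so small that $g_j$ converges smoothly to a metric $g$ which lies in all the neighbourhoods given by the proposition. Thus:
\begin{equation}\label{eq:final}
\text{every $\Omega_{j+1}$-regular function for $g_j$ is within $2^{-j}\delta$ of $\cS(g)$.}
\end{equation}
In type I the boundary is umbilic for $g$. In type II, $g$ is induced by an embedding close to the identity, whose image is uniformly convex. Choose a compact set $K\subset\bigcap_j\Omega_j$ with $|\Omega\setminus K|<\delta$.

We prove (1) of Definition \ref{def:flex}. If $v$ is smooth and positive, with strictly positive defect for $g$, then $v\in\cS^+(g_j)$ for large $j$. By Lemma \ref{lem:bal} and \eqref{eq:final} there are $u_j\in\cS(g)$ with
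\[
\|u_j-v\|_{L^1(K)}+\|(u_j-v)_+\|_{L^1(X)}\to0.
\]
By the density in Lemma \ref{lem:super}, the same holds for every $v\in\cS^+(g)$. A subsequence of $u_j$ converges in $L^1(X)$, and its limit has the required properties.

We prove (2). Let $\mathfrak m$ be a defect carried by $K$. The case $\mathfrak m=0$ follows from (1) with $v=0$, so let $\mathfrak m\neq0$. Monotone iteration from $0$ gives the smallest supersolution $v$ with defect at least $\mathfrak m$, and it satisfies $Av=cv^p+\mathfrak m$. Fix $\theta<1$. By (G2), for large $j$ the function $v_j=\theta G_{g_j}(cv^p\,d\sigma_g+\mathfrak m)$ satisfies $v_j\le v$ and is a supersolution for $g_j$ with defect at least $\theta\mathfrak m$.

By \eqref{eq:semi}, applied to $g_j$, there are smooth functions $v_{j,t}\to v_j$ in $L^1$ and smooth $\mathfrak m_t\ge0$, converging weakly to $\theta\mathfrak m$ as $t\to0$, such that $A_{g_j}v_{j,t}\ge cv_{j,t}^p+\mathfrak m_t$. Take $\zeta\in C_c^\infty(\Omega_{j+1})$ with $0\le\zeta\le1$ and $\zeta=1$ on $K$. For $0<\theta'<1$ the minimal solution of
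\[
A_{g_j}w=cw^p+\theta'\zeta\mathfrak m_t
\]
is smooth and at most $v_{j,t}$. For small $t$ it is positive and strictly increasing in $\theta'$. As in Lemma \ref{lem:bal}, it is therefore $\Omega_{j+1}$-regular for all but countably many $\theta'$.

We let $\theta'\to1$ and $t\to0$, then $j\to\infty$, and finally $\theta\to1$. By \eqref{eq:final}, Lemma \ref{lem:super} and Fatou's lemma, we obtain $u\in\overline{\cS(g)}$ with $u\le v$ and defect at least $\mathfrak m$. By minimality $u=v$.
\end{proof}

\section{Appendix}

We complete the proof of Proposition \ref{prop:one}. We use the dilated coordinates, and write $\mu=1+\vartheta$ and $U=U_{(0,1)}$. It suffices to consider real parameters.

\begin{lem}\label{lem:I}
In type I we have $I_1(U_P)=0$. For $n\ge49$ one can choose $H$ so that $F$ has a nondegenerate critical point at $(\eta,\mu)=(0,1)$.
\end{lem}

\begin{proof}
The tensor $h=h_\ep$ is trace-free and has no normal components. So $\exp(\tau h)$ has determinant one and minimal boundary, and
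\[
2I_1(u)=\int_{\R^n_+}\big(-h_{ij}\partial_iu\,\partial_ju+c_n\partial_i\partial_jh_{ij}\,u^2\big).
\]
This vanishes at $U_P$, because $\partial_iU_P\partial_jU_P-c_n\partial_i\partial_j(U_P^2)$ is a multiple of $\delta_{ij}$.

Let $\mathsf J$ be the complex structure of $\R^{12}$, and put $\rho=|y|^2$ and
\[
H^0=\mathsf Jy\otimes\mathsf Jy-\tfrac1{11}(\rho\,\mathrm{Id}-y\otimes y),\qquad H=f(\rho)H^0,\qquad f=\sum_{i=0}^3f_i\rho^i.
\]
The tensor $H^0$ is harmonic, trace-free and divergence free. It satisfies $H^0y=0$ and $|H^0|^2=b\rho^2$ with $b=10/11$. Hence $H$ is divergence free, $|\partial H^0|^2=28b\rho$, and
\[
|\partial H|^2=2b\sum_{i,j}\beta_{ij}f_if_j\rho^{i+j+1},\qquad\beta_{ij}=14+2(i+j)+2ij.
\]

For a trace-free and divergence free $H$, the scalar curvature of $\exp(\tau H)$ is $-\frac14\tau^2|\partial H|^2+O(\tau^3)$ (see \cite{B}). The functional $I_1'(U_P)$ is given by the function $H_{ij}\partial_i\partial_jU_P$. This is $O(|\eta|^2)$, since $H(y-\eta,y-\eta)=H(\eta,\eta)$. By \eqref{eq:second},
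\[
F=\frac14\int_{\R^n_+}|H\nabla U_P|^2-\frac{c_n}8\int_{\R^n_+}|\partial H|^2U_P^2+O(|\eta|^4).
\]
By invariance under the unitary group, $F$ depends only on $|\eta|$ and $\mu$.

Put $M_j=\int_{\R^n_+}\rho^jU^2$. Integrating first in $x$ and then in $t$ we get
\[
M_j=C\,\Gamma(6+j)\,\Gamma\Big(\frac N2-2-j\Big)\frac{N-4-2j}{N-3-2j}.
\]
Then $F(0,\mu)=-\frac{c_nb}4\sum\beta_{ij}f_if_jM_{i+j+1}\mu^{2(i+j+2)}$. So at $(0,1)$ the derivatives $\mu\partial_\mu F$ and $(\mu\partial_\mu)^2F$ are nonzero multiples of the quadratic forms
\[
\mathcal P_l(f)=\sum_{i,j}(i+j+2)^l\beta_{ij}M_{i+j+1}f_if_j,\qquad l=1,2.
\]
To compute $\Delta_\eta F$ we use $H(y-\eta)=-H\eta$ and $\partial_\rho^2(U^2)=2a(2a+1)U^2((1+t)^2+|x|^2)^{-2}$, and we integrate by parts in $\rho$. We obtain $\Delta_\eta F(0,1)=c_nb\,\mathcal Q(f)$, where
\[
\mathcal Q(f)=\sum_{i,j}(i+j+6)\big(2(i+j)+14-(i+j+1)\beta_{ij}\big)M_{i+j}f_if_j.
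\]
We need $f$ with $\mathcal P_1(f)=0$ and $\mathcal P_2(f)\mathcal Q(f)\ne0$.

First we show that $\mathcal P_1$ takes a negative value. Let $\mathcal P^*$ be the form $\mathcal P_1$ with $M_j$ replaced by $M_j^*=\Gamma(6+j)\Gamma(22-j)$. For $1\le j\le7$ the numbers $2^jM_j^*$ are proportional to
\[
3230,\quad2261,\quad1904,\quad1904,\quad2240,\quad3080,\quad4928.
\]
So in the basis $(2\rho)^i$ the matrix of $\mathcal P^*$ is a positive multiple of
\[
\begin{pmatrix}1615&1938&2448&3400\\1938&2720&4080&6720\\2448&4080&7200&13860\\3400&6720&13860&30976\end{pmatrix}.
\]
On the vector $(-11,21,-12,2)$ this form has the value $2555639-2555804=-165$.

We have $N\ge48$. The quotient $\Gamma(22-j)/\Gamma(N/2-2-j)$ equals $1$ if $N=48$, and otherwise it is a positive multiple of $\int_0^1\sigma^{21-j}(1-\sigma)^{N/2-25}d\sigma$. Also
\[
\frac{N-3-2j}{N-4-2j}=1+\frac12\int_0^1\sigma^{N/2-3-j}d\sigma.
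\]
A product of moment sequences is a moment sequence. Thus $M_j^*=M_j\int_1^\infty\sigma^jd\varpi(\sigma)$ for $1\le j\le7$, with a positive measure $\varpi$. Consequently
\[
\mathcal P^*(f)=\int_1^\infty\sigma\,\mathcal P_1\big(f(\sigma\,\cdot)\big)\,d\varpi(\sigma),
\]
and $\mathcal P_1$ takes a negative value as well.

Next, $M_j/\Gamma(6+j)$ is logarithmically convex, so $M_4^2\le\frac{7\cdot8\cdot9}{10\cdot11\cdot12}M_1M_7$. Hence $(100M_4)^2<(28M_1)(352M_7)$, which says that $\mathcal P_1$ is positive definite on the span of $1$ and $\rho^3$. So $\mathcal P_1$ is indefinite of rank at least three. It is therefore irreducible, and it divides every polynomial which vanishes on its real zeros \cite[Theorem 4.5.1]{BCR}.

It does not divide $\mathcal P_2$, since $\mathcal P_2/\mathcal P_1$ takes different values at $f=1$ and $f=\rho$. It does not divide $\mathcal Q$, since $\mathcal Q(1)=0\ne\mathcal P_1(1)$ and $\mathcal Q(\rho)\neq0$. Hence $\mathcal P_2\mathcal Q$ is nonzero at some real zero of $\mathcal P_1$.
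\end{proof}

\begin{lem}\label{lem:II}
In type II we have $I_1(U_P)=0$. For all large $n$ one can choose $\Phi$ so that $F$ has a nondegenerate critical point at $(\eta,\mu)=(0,1)$.
\end{lem}

\begin{proof}
A M\"obius transformation takes the half space to the unit ball and $U_P$ to a constant. Up to a positive factor the functional becomes
\[
\frac12\int_M|\nabla u|^2+\frac a2\int h_gu^2-\frac a{p+1}\int u^{p+1},
\]
with critical point $u=1$. At $u=1$ it equals $\frac a{2N}\int(Nh_g-(N-1))$.

Move the unit sphere with normal speed $\phi$. Let $\Delta$ be the Laplacian of $\mathbb S^N$, let $\mathsf D=-\Delta-N$, and let $\Lambda$ be the operator which multiplies spherical harmonics of degree $j$ by $j$. The variation of $Nh_g$ is $\mathsf D\phi$. The first variation of $\int(Nh_g-(N-1))$ is $\int(2\sigma_2-(N-1)Nh_g)\phi$, where $\sigma_2$ is the second elementary symmetric function of the principal curvatures. It vanishes at the unit sphere, which gives $I_1(U_P)=0$. Differentiating once more, we find that \eqref{eq:crit} becomes
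\[
\frac{a^2}{2N}\langle\phi,\mathsf D\phi\rangle+\frac aN\langle\mathsf D\phi,w\rangle+\frac12\langle w,(\Lambda-1)w\rangle.
\]
Since $\mathsf D=(\Lambda-1)(\Lambda+N)$, its critical value is $-\frac{a^2}{2N^2}\langle\phi,\Lambda\mathsf D\phi\rangle$.

We apply this to the compactly supported $\psi_\ep$ and let $\ep\to0$. The speeds converge in $H^2(\mathbb S^N)$ for large $N$. In stereographic coordinates we obtain, with $C_n>0$,
\begin{equation}\label{eq:FII}
F(\eta,\mu)=-C_n\langle\phi,\Lambda\mathsf D\phi\rangle,\qquad\phi=\frac{\Phi(\eta+\mu y)}{\mu\,\sigma},\qquad\sigma=\frac{1+|x|^2}2.
\end{equation}

Now normalize the measure of $\mathbb S^N$ to have mass one. Let $\phi=\Phi_0(\sqrt Ny)/\sigma$, where $\Phi_0$ is any fixed polynomial of degree at most $4$ on $\R^{22}$. We claim that
\begin{equation}\label{eq:gauss}
N^{-1}\langle\phi,\Lambda\mathsf D\phi\rangle\to\int_{\R^{22}}|\partial^2\Phi_0|^2d\gamma\qquad\text{as }N\to\infty,
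\end{equation}
where $\gamma$ is the standard Gaussian measure.

As $N\to\infty$, $\sqrt Ny$ converges in law to $\gamma$ and $\sigma$ converges in law to $1$. The moments of any fixed order of $\sqrt Ny$ and $\sigma^{\pm1}$ stay bounded. We have $\Delta=\sigma^2\Delta_x-(N-2)\sigma\,x\cdot\nabla$. So $N^{-1}\Delta$ maps a polynomial in $\sqrt Ny$ and $\sigma^{\pm1}$ to another one, with bounded coefficients. Thus $\|\Delta^j\phi\|_{L^2}=O(N^j)$ for $j\le2$.

From $-\Delta=\Lambda(\Lambda+N-1)$ we get $(N-1)\Lambda=-\Delta-\Lambda^2$ and $\Lambda\le-\Delta/(N-1)$. Therefore
\[
(N-1)\langle\phi,\Lambda\mathsf D\phi\rangle=\langle-\Delta\phi,\mathsf D\phi\rangle+O(N).
\]
Denote trace-free parts by a circle. By Bochner's formula and the conformal covariance of the trace-free Hessian,
\[
\frac{N-1}N\langle-\Delta\phi,\mathsf D\phi\rangle=\int_{\mathbb S^N}|(\nabla^2\phi)^\circ|^2=\int_{\mathbb S^N}\sigma^2|(\partial_x^2(\sigma\phi))^\circ|^2.
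\]
The trace contributes $O(N)$, so the last integral is $N^2(\int|\partial^2\Phi_0|^2d\gamma+o(1))$. This proves \eqref{eq:gauss}.

Take $\Phi(y)=\Phi_0(\sqrt Ny)$ with $\Phi_0=|y|^4/4-30|y|^2$. Then
\[
|\partial^2\Phi_0|^2=30|y|^4-2880|y|^2+79200.
\]
The convergence \eqref{eq:gauss} is that of quadratic forms on a finite dimensional space. So by \eqref{eq:FII} a negative multiple of $F(\eta/\sqrt N,\mu)$ converges in $C^2_{\rm loc}$ to
\begin{multline*}
\mu^2\int|\partial^2\Phi_0(\eta+\mu y)|^2d\gamma(y)\\
=15840\,\mu^2(5-4\mu^2+\mu^4)+1440\,\mu^2(\mu^2-2)|\eta|^2+30\,\mu^2|\eta|^4.
\end{multline*}
This function has a nondegenerate critical point at $(0,1)$. Since $F$ is even in $\eta$, for large $n$ it has a nondegenerate critical point $(0,\mu_n)$ with $\mu_n\to1$. We replace $\Phi(y)$ by $\mu_n^{-1}\Phi(\mu_ny)$.
\end{proof}

\end{document}
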